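# Monochromatic or rainbow copies of every non-equilateral triangle in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a non-degenerate, non-equilateral triangle. We prove that every colouring of the Euclidean plane, with any number of colours, contains a congruent copy of $T$ that is monochromatic or rainbow. This answers a question of Gehér, Sagdeev and Tóth, whose answer was previously known for 36 triangle shapes. No regularity of the colouring is assumed, and no computation is used.

## 1. Introduction

A *triangle* is a set of three non-collinear points. A *copy* is a congruent copy, with reflections allowed. Write $\mathbb R^n\to_{\rm MR}T$ if every colouring of $\mathbb R^n$, by an arbitrary set of colours, contains a copy of $T$ that is monochromatic or *rainbow* (has three different colours).

### Previous results

Erdős, Graham, Montgomery, Rothschild, Spencer and Straus [2] conjectured that every two-colouring of the plane contains a monochromatic copy of every non-equilateral triangle. Alternating strips show that equilateral triangles must be excluded. Rauch-Müller and Sagdeev [8] survey the partial results. They also report that a full solution, consisting of a sketch and Lean code, was announced in a GitHub repository on 19 October 2026. We have not seen that argument, and we claim no priority for the two-colour statement.

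For an unrestricted number of colours, the following was known.

- $\mathbb R^3\to_{\rm MR}T$ for the triangle with sides $1,\sqrt3,2$ (Mao, Ozeki and Wang [6]), for right triangles (Cheng and Xu [1]), and for acute triangles (Gehér, Sagdeev and Tóth [5]).
- $\mathbb R^4\to_{\rm MR}T$ for obtuse triangles (Fang, Ge, Shu, Xu, Xu and Yang [4]).
- $\mathbb R^2\to_{\rm MR}T$ for 36 specific triangles of the triangular lattice, by a computer search [8, Theorem 3].

Gehér, Sagdeev and Tóth [5] asked whether the plane suffices for every non-equilateral triangle. This strengthening of the two-colour conjecture is restated as Conjecture 2 in [8].

### The new result

**Theorem 1.** *For every non-equilateral triangle $T$ we have $\mathbb R^2\to_{\rm MR}T$.*

Together with [5] and the strip colouring, this determines the least $n$ with $\mathbb R^n\to_{\rm MR}T$ for every triangle: it is $3$ if $T$ is equilateral and $2$ otherwise. The convention in [8] also admits collinear triples as triangles. Theorem 1 does not cover those.

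### Method and credit

Our proof contains analogues of two devices that Zhao and Ge [9] use on spheres. One is the *diamond*, two triangles with a common side, which forces the colour of a point. The other is the *transitive circle*, on which the colour flips across every chord of a given length.

We show that planar analogues of transitive circles occur only around a null set of centres (Lemma 5). In a measurable counterexample, diamonds therefore force the colour of almost every relevant point, and this produces monochromatic open sets. We then move local information around the plane by reflecting $T$ in its sides, and reach a contradiction (Section 3). The use of density points in colouring problems goes back to Falconer [3].

To reach arbitrary colourings we follow the averaging strategy of OpenAI [7], which rests on a rigidity theorem for the algebraic plane. We need its analogue for all real distances and prove this in Section 5, so nothing here depends on [7]. Averaging yields only a *pairwise independent random* colouring, which need not be deterministic. Sections 4 and 6 deal with this by using the laws of the random colours as new colours.

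## 2. Measure-theoretic lemmas

Fix a non-equilateral triangle $T$ and identify the plane with $\mathbb C$. An *edge* is a pair of points whose distance is a side length of $T$.

The *placements* of a finite set $P$ are the sets $z+e^{i\theta}P$, and "almost every" (a.e.) refers to $dz\,d\theta$. This measure does not depend on the initial position of $P$. So in a.e. placement, each point, pair and triple avoids any prescribed null set of its own placements. "A.e. copy" refers to placements of both $T$ and its mirror image.

For $h,h'\ne0$ we will use the following fact:

$$\text{the image of } d\theta\,d\theta' \text{ under } (\theta,\theta')\mapsto e^{i\theta}h+e^{i\theta'}h' \text{ is absolutely continuous.}\tag{1}$$

It holds because the Jacobian vanishes only on a null set.

A *Borel colouring* is a Borel map from $\mathbb C$ to a compact metric space. At most countably many of its colour classes have positive measure.

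**Lemma 2.** *Let $c$ be a Borel colouring and $r>0$. For a.e. $(x,\theta)$, if $c(x)=c(x+re^{i\theta})$, then the class of this colour has positive measure.*

*Proof.* Let $D$ be the union of the null classes, which is a Borel set. For $y\in D$, (1) shows that $c(y-re^{i\theta}+re^{i\theta'})\ne c(y)$ for a.e. $(\theta,\theta')$. Substituting $y=x+re^{i\theta}$ gives

$$\int_D\big|\{\theta\in[0,2\pi):c(x+re^{i\theta})=c(x)\}\big|^2\,dx=0.\qquad\square$$

**Lemma 3.** *Let $\varphi,\psi:\mathbb C\to\mathbb R$ be measurable. Suppose that $\varphi(x')=\psi(y')$ for a.e. placement $(x',y')$ of an edge $(x,y)$ near $(x,y)$. Then $\varphi$ is a.e. constant near $x$, and $\psi$ is a.e. constant near $y$.*

*Proof.* Composing with $\arctan$, assume both functions are bounded. Put $v=y-x$. Translation is continuous in $L^1_{\rm loc}$. So for every small $\theta$ we have $\psi(x'+e^{i\theta}v)=\varphi(x')$ for a.e. $x'$ in a fixed disc about $x$.

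Differentiating in $\theta$ shows that the distributional derivative of $\psi$ in direction $ie^{i\theta}v$ vanishes near $y$. Two values of $\theta$ give $\nabla\psi=0$ there. The same argument applies to $\varphi$. $\square$

The next lemma allows the centre of rotation to range over an arbitrary measurable set.

**Lemma 4 (pivot lemma).** *Let $p,q\in\mathbb C$ be linearly independent over $\mathbb R$. Let $F\subset\mathbb C$ and $\varphi,\psi:\mathbb C\to\mathbb R$ be measurable, and let $J$ be an open interval. Suppose that*

$$\varphi(z+e^{i\theta}p)=\psi(z+e^{i\theta}q)\quad\text{for a.e. }(z,\theta)\in F\times J.$$

*Then, for a.e. $z\in F$, this common value is a.e. independent of $\theta\in J$.*

*Proof.* Passing to rational sublevel sets, assume $\varphi$ and $\psi$ take values in $\{0,1\}$. After scaling and shifting $\theta$, assume $p-q=1$. Then $\operatorname{Im}p\neq0$. Consider the thin rectangle

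$$P_r=\{p+r^2s+irt:\ |s|,|t|\le1\},$$

and let $m_r(z,\theta)$ be the mean of $\varphi$ on $z+e^{i\theta}P_r$. It is continuous in $\theta$. Fix a compact interval $J_0\subset J$.

*Claim. If $z_0$ is a density point of $F$, then $m_r(z_0,\theta)(1-m_r(z_0,\theta))\to0$ as $r\to0$, uniformly for $\theta\in J_0$.*

Choose coordinates so that $z_0=0$ and $\theta=0$. The estimates below are uniform in this choice. Fix $K>1$; implied constants may depend on $K$ and $p$.

Take independent uniform points $y=p+r^2s+irt$ and $y'=p+r^2s'+irt'$ of $P_r$. The event $E=\{|t-t'|>1/K\}$ has probability at least $1-1/K$. On $E$ we can write $y-y'=i\rho e^{i\beta}$ with real $\rho,\beta=O(r)$. Put

$$\alpha=\beta+\arcsin(\rho/2),\qquad \alpha'=\beta-\arcsin(\rho/2).$$

Then $\alpha,\alpha'=O(r)$, and $y-e^{i\alpha}=y'-e^{i\alpha'}$. Call this point $x$.

We bound some densities, all restricted to $E$.

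- The pair $(y,y')$ has density $O(r^{-6})$.
- The substitution $y'=y-e^{i\alpha}+e^{i\alpha'}$ has Jacobian $|\sin(\alpha-\alpha')|=O(r)$. So $(y,\alpha,\alpha')$ has density $O(r^{-5})$, and $(y,\alpha)$ has density $O(r^{-4})$.
- Put $z=y-e^{i\alpha}p$, so that $|z|=O(r)$. For fixed $z$, the condition $y\in P_r$ confines $\operatorname{Re}(e^{i\alpha}p)$ to an interval of length $2r^2$. As $\operatorname{Im}p\ne0$, it confines $\alpha$ to a set of length $O(r^2)$. Thus $z$ has density $O(r^{-2})$.

Since $0$ is a density point of $F$, it follows that $\mathbb P(E,\ z\notin F)\to0$.

We have $y=z+e^{i\alpha}p$ and $x=z+e^{i\alpha}q$, and the law of $(z,\alpha)$ is absolutely continuous. So $\varphi(y)=\psi(x)$ on $E$, outside an event of probability $o(1)$. By symmetry the same is true of $\varphi(y')=\psi(x)$. Hence

$$2m_r(1-m_r)=\mathbb P(\varphi(y)\neq\varphi(y'))\le 1/K+o(1).$$

Since $K$ is arbitrary, the claim follows.

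By the claim and continuity, the oscillation of $m_r(z_0,\cdot)$ on $J_0$ tends to zero. Also $m_r(z,\theta)\to\varphi(z+e^{i\theta}p)$ in $L^1_{\rm loc}$, and therefore a.e. along a subsequence. For a.e. $z\in F$ the limit is thus a.e. constant on $J_0$. Finally, exhaust $J$ by compact intervals. $\square$

If $\{0,p,q\}$ is a copy of $T$, put

$$(h_0,\dots,h_5)=(p,\ q,\ q-p,\ -p,\ -q,\ p-q),\tag{2}$$

with indices modulo 6. Each $\{0,h_k,h_{k+1}\}$ is a copy of $T$. Also $h_{k+3}=-h_k$, and $h_k,h_{k+2}$ are linearly independent. The *hexagon at $(x,\theta)$* has centre $x$ and vertices $x+e^{i\theta}h_k$.

Using $T$ and its mirror image gives two families of hexagons. Every copy of $T$ with a marked vertex $x$ consists of $x$ and two consecutive vertices of a hexagon centred at $x$. The next lemma applies to either family.

**Lemma 5 (transitive circles are rare).** *Let $A,S\subset\mathbb C$ be measurable. Suppose a.e. hexagon centred in $S$ either misses $A$ or meets $A$ in exactly three alternate vertices. Then a.e. hexagon centred in $S$ misses $A$.*

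*Proof.* For each $k$ we have $1_A(x+e^{i\theta}h_k)=1_A(x+e^{i\theta}h_{k+2})$ a.e. on $S\times\mathbb R$. By Lemma 4, for a.e. $x\in S$ each of the six indicators is a.e. independent of $\theta$. Replacing $\theta$ by $\theta+\pi$ shows that those with indices $k$ and $k+3$ agree. So all six agree, and by hypothesis they are zero. $\square$

## 3. Borel colourings

**Theorem 6.** *There is no Borel colouring in which a.e. copy of $T$ has exactly two colours.*

*Proof.* Suppose there is one. Let $A_j$ be its classes of positive measure. Let $U_j$ be the largest open set for which $U_j\setminus A_j$ is null. Put

$$e(x,y)=\sum_j1_{A_j}(x)1_{A_j}(y).$$

By Lemma 2,

$$e(x,y)+e(y,z)+e(z,x)=1\quad\text{for a.e. copy }xyz.\tag{3}$$

**Step 1. Some $U_j$ contains both ends of an edge.**

Call $x\in A_j$ *active* if, for some side length $\ell$, the circle of radius $\ell$ about $x$ meets $A_j$ in positive length. By Lemma 2 and Fubini's theorem, a.e. monochromatic edge has active ends. By (3), monochromatic edges have positive measure. It therefore suffices to show that a.e. active point of $A_j$ lies in $U_j$.

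Fix one family of hexagons. For $l\ne j$, call $\theta$ a *witness of type $(k,j,l)$ for $x$* if

$$x+e^{i\theta}h_k\in A_j,\qquad x+e^{i\theta}h_{k+1}\in A_l,\qquad x+e^{i\theta}h_{k+2}\in A_l.$$

These three points form a diamond with $x$.

(a) *For a.e. $x$, if the witnesses of type $(k,j,l)$ have positive measure, then $x\in A_j$.*

Indeed, the first triangle of the diamond forces $x\in A_j\cup A_l$, and the second forces $x\notin A_l$.

(b) *For a.e. active $x\in A_j$, the witnesses of some type $(k,j,l)$ have positive measure.*

Let $S$ be the set of points of $A_j$ for which no such type has positive measure. Consider a.e. hexagon $w_0,\dots,w_5$ centred in $S$. If $w_k\in A_j$, then $w_{k+1}\notin A_j$. If also $w_{k+2}\notin A_j$, then by (3) the points $w_{k+1},w_{k+2}$ lie in one class $A_l$, giving a witness. So $w_{k+2}\in A_j$.

Lemma 5 now shows that a.e. hexagon centred in $S$ misses $A_j$. The lengths $|h_k|$ include all side lengths, so a.e. point of $S$ is inactive. This proves (b).

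We now use two levels of witnesses. Choose a type $(k,j,l)$ and three further types $\tau_0,\tau_1,\tau_2$ whose middle entries are $j,l,l$ respectively. Let $W(x)$ be the measure of the set of $(\theta,\theta_0,\theta_1,\theta_2)\in[0,2\pi)^4$ such that

$$\theta_m\text{ is a witness of type }\tau_m\text{ for }x+e^{i\theta}h_{k+m}\qquad(m=0,1,2).$$

This is the integral of a product of nine indicators, each evaluated at a point of the form $x+e^{i\theta}h+e^{i\theta_m}h'$. By (1) and continuity of translation, each factor depends continuously on $x$ in $L^1([0,2\pi)^4)$. Hence $W$ is continuous.

Applying (a) twice shows that a.e. point of the open set $\{W>0\}$ lies in $A_j$. Thus $\{W>0\}\subset U_j$.

Conversely, for a.e. $(x,\theta)$ with $x\in A_j$ and $\theta$ a witness of type $(k,j,l)$, the three witness points are active, because each lies on a monochromatic edge. There are only countably many types. Applying (b) twice therefore shows that a.e. active point of $A_j$ lies in one of the sets $\{W>0\}$. This completes Step 1.

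**Step 2. Split edges and their germs.**

Call an edge $(x,y)$ *split* if there are measurable $\varphi,\psi:\mathbb C\to\mathbb R$ with

$$e(x',y')=\varphi(x')+\psi(y')$$

for a.e. placement $(x',y')$ near $(x,y)$. This condition is open and is symmetric in the two ends.

The *germ of the edge at $x$* is the germ of $\varphi$ at $x$, modulo null sets and additive constants. By Lemma 3 it does not depend on the splitting. The germ at $y$ is defined likewise. Directly from the definitions:

$$\text{if }x\in U_j,\text{ then every edge }(x,y)\text{ is split, with germ }1_{A_j}\text{ at }y.\tag{4}$$

*Transport rule. If $xyz$ is a copy of $T$ and $(x,y)$ is split with germ $\varphi$ at $x$, then $(x,z)$ is split with germ $-\varphi$ at $x$.*

To prove this, parametrise the nearby copies by

$$x'=z'+e^{i\theta}(x-z),\qquad y'=z'+e^{i\theta}(y-z),$$

where $z'$ lies in a small disc $O$ about $z$ and $\theta$ lies in a small interval about $0$. By (3),

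$$\varphi(x')+e(x',z')=1-\psi(y')-e(y',z')\quad\text{a.e.}$$

Partition $O$ into the countably many sets $O\cap A_j$ and the remainder. When $z'$ is restricted to one part, the left side is a function of $x'$ alone and the right side is a function of $y'$ alone. Lemma 4, applied to each part, shows that the common value is a.e. a measurable function $\chi(z')$. Thus $e(x',z')=-\varphi(x')+\chi(z')$, which proves the rule.

**Step 3. Every germ of a split edge is zero.**

Let $\alpha_1,\alpha_2,\alpha_3$ be the angles of $T$. Let $\Gamma$ be the multiplicative group generated by the three numbers $e^{2i\alpha_m}$. Their product is $1$, so any two of them generate $\Gamma$.

A *move* replaces a vector $v$ by a vector $v'$ such that $\{0,v,v'\}$ is a copy of $T$. By the transport rule, a move preserves whether $(x,x+v)$ is split, and it negates the germ at $x$. We need two observations.

- By (2), three moves take $v$ to $-v$.
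- An even number of moves takes $v$ to $\gamma v$, for any $\gamma\in\Gamma$. Indeed, reflecting $\{0,v,v'\}$ in the line $\mathbb Rv'$ shows that two moves take $v$ to $e^{\pm2i\alpha_m}v$. Either sign is possible, and $\alpha_m$ can be either angle adjacent to a side of length $|v|$.

If $-1\in\Gamma$, an odd number of moves takes $v$ to itself. Every germ then equals its negative, and so is zero.

Suppose now that $-1\notin\Gamma$. If $\Gamma$ has finite order $n$, then all angles of $T$ are multiples of $\pi/n$. Hence $n\ge3$, with equality only for an equilateral triangle. So $\Gamma$ is infinite or has odd order at least 5.

It follows that the additive group generated by $\Gamma$ is dense in $\mathbb C$. Indeed, the identity component of its closure is a $\Gamma$-invariant real subspace, so it is $\{0\}$ or $\mathbb C$. In the first case the group would be a $\Gamma$-invariant lattice. But a group of rotations preserving a lattice has order $1,2,3,4$ or $6$.

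For an edge vector $v$, consider the closed set

$$\Sigma_v=\{x:(x,x+v)\text{ is not split}\}.$$

The moves give $\Sigma_v=\Sigma_{\pm\gamma v}$ for all $\gamma\in\Gamma$. Reversing edges gives $\Sigma_{\gamma v}+\gamma v=\Sigma_{-\gamma v}$. So $\Sigma_v$ is invariant under translation by every $\gamma v$, and hence under a dense group of translations. By Step 1 and (4) it is not the whole plane. It is therefore empty, and every edge is split.

For fixed $x$, the germ at $x$ of $(x,x+e^{i\theta}v)$ is locally constant in $\theta$, because one splitting serves all nearby edges. So the germs for $v$ and $-v$ are equal. Three moves show that they are also opposite. Hence they are zero.

**Step 4. The contradiction.**

By Step 1, choose $U_j$ containing an edge, of length $\ell$ say. Let $x\in U_j$. By (4) and Step 3, $1_{A_j}$ is a.e. constant near each point of the circle of radius $\ell$ about $x$. By connectedness, this circle is contained in $U_j$ or is disjoint from it.

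The set of $x\in U_j$ whose circle meets $U_j$ is therefore non-empty and closed under all steps of length $\ell$. So it is the whole plane. The colouring is then a.e. constant, contradicting (3). $\square$

## 4. Pairwise independent colourings

Let $\mathcal P$ be the compact metrisable space of probability measures on $[0,1]$. For finite signed measures $s,t$ on $[0,1]$, write $s_a=s(\{a\})$ and

$$\langle s,t\rangle=\sum_a s_at_a=(s\times t)(\text{diagonal}),\qquad \|s\|^2=\langle s,s\rangle.$$

This form is positive semidefinite. Call $(s,t,u)\in\mathcal P^3$ *admissible* if

1. $s,t,u$ are collinear in the space of signed measures;
2. $\langle s,t\rangle+\langle t,u\rangle+\langle u,s\rangle=1$;
3. $s,t,u$ do not all have the same atomic part, that is, $\|s-t\|+\|t-u\|>0$.

These are symmetric Borel conditions. We will use the following uniqueness property:

$$\text{if }\|s\|\ne\|t\|,\text{ then at most one }u\text{ satisfies conditions 1 and 2.}\tag{5}$$

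Indeed, condition 1 gives $u=s+\lambda(t-s)$. Condition 2 is then a linear equation in $\lambda$ with coefficient $\|t\|^2-\|s\|^2$.

**Proposition 7.** *Let $D\subset\mathbb C$ be countable and contain every copy of $T$ of which it contains two vertices. Let $(X_x)_{x\in D}$ be pairwise independent random variables in $[0,1]$. Suppose that every copy in $D$ almost surely receives exactly two values. Then the three laws on any copy in $D$ form an admissible triple.*

*Proof.* Fix a copy. For $\varphi,\psi\in C[0,1]$, consider the determinant with rows $(1,\varphi(X_v),\psi(X_v))$, where $v$ runs over the copy. It vanishes almost surely. Each term involves only two vertices, so by pairwise independence the determinant of the expectations also vanishes. As $\varphi,\psi$ are arbitrary, condition 1 follows. Condition 2 says that the expected number of monochromatic sides is one.

Suppose condition 3 fails, and let $s$ be the common atomic part. Then $\|s\|^2=1/3$. Call a point *plain* if its law has atomic part $s$.

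*Finding a point with plain neighbours.* Let $\mathcal C$ be the family of copies reachable from the given one by successively sharing sides. We claim that each member has at least two plain vertices.

Suppose a member has two plain vertices and a non-plain vertex with law $t$. Condition 2 gives $\langle s,t\rangle=1/3$, so $\|t\|^2=1/3+\|t-s\|^2>1/3$. By (5), a copy that shares a side through this non-plain vertex has a plain third vertex. A copy that shares a side with two plain ends obviously has two plain vertices. The claim follows by induction.

Choose a vertex $x$ of a member of $\mathcal C$, non-plain if possible. In every member containing $x$, the other two vertices are plain. Let $t$ be the law of $X_x$. Then

$$\sum_at_as_a=1/3.\tag{6}$$

Since $T$ is not equilateral, we can name a member $xyz$ so that $|x-z|\ne|y-z|$. Reflections in the line $xy$ and in the perpendicular bisector of $xy$ then give four distinct points $z_1=z,z_2,z_3,z_4$ that complete $xy$ to a copy. All four are plain.

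*Reduction to three equally likely values.* By (6), some $a$ has $t_a>0$ and $s_a\ge1/3$. Take any such $a$, and put $\sigma=s_a$ and $\tau=t_a$. Given $X_x=a$, the events $X_y=a$ and $X_z=a$ are disjoint and each has probability $\sigma$. Hence $\sigma\le1/2$.

Let $N=\frac14\#\{m:X_{z_m}=a\}$. Pairwise independence gives $\mathbb EN=\sigma$ and $\mathbb EN^2=(\sigma+3\sigma^2)/4$. Because each copy has exactly two values, $N$ vanishes outside the three disjoint events in the table. Define $Y$ by the last column, and let $Y=0$ elsewhere.

| Event $E$ | $\mathbb P(E)$ | $\mathbb E[N1_E]$ | $Y$ on $E$ |
|---|---|---|---|
| $X_x=a\ne X_y$ | $\tau(1-\sigma)$ | $\sigma\tau$ | $\sigma/(1-\sigma)$ |
| $X_y=a\ne X_x$ | $\sigma(1-\tau)$ | $\sigma^2$ | $1/2$ |
| $X_x=X_y\ne a$ | $1/3-\sigma\tau$ | $\sigma(1-\sigma-\tau)$ | $3\sigma/2$ |

Expanding the square gives

$$\begin{aligned}
0\le\frac{\mathbb E(N-Y)^2}{\sigma^2}
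&=3\sigma+\frac1{2\sigma}-\frac52-\tau\Big(\frac1{1-\sigma}+\frac1{4\sigma}+\frac{9\sigma}4-3\Big)\\
&=-(3\sigma-1)\Big(\frac{1-2\sigma}{2\sigma}+\frac{\tau}{2(1-\sigma)}+\frac{\tau(3\sigma-1)}{4\sigma}\Big).
\end{aligned}$$

The last bracket is positive. So $\sigma=1/3$, and $N=Y$ almost surely. The second row of the table now gives $\sigma^2=\sigma(1-\tau)/2$, so $\tau=1/3$.

We have shown that $s_a\le1/3$ whenever $t_a>0$. By (6), $t$ is then purely atomic, and $s_a=1/3$ at each of its atoms. By the previous paragraph, each of these atoms also has $t_a=1/3$. So $X_x$ and the variables at all plain points are uniform on the same three values.

*Excluding three equally likely values.* Rename these values as the cube roots of unity. The variables at distinct plain points are then orthonormal. Each product $X_xX_yX_{z_m}$ is a cube root of unity other than 1, so its real part is $-1/2$. Therefore

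$$\mathbb E\Big|X_xX_y+\frac12\sum_{m=1}^4\overline{X_{z_m}}\Big|^2=1+1-2=0.$$

That is, $X_xX_y=-\frac12\sum_m\overline{X_{z_m}}$.

Let $y'\neq y$ be the reflection of $y$ in the line $xz$. The same identity holds for the edge $xy'$ and its four completing points $z'_m$, one of which is $z$. Consequently

$$0=\mathbb E\big[X_y\overline{X_{y'}}\big]=\mathbb E\big[X_xX_y\overline{X_xX_{y'}}\big]=\tfrac14\#\{(m,n):z_m=z'_n\}\ge\tfrac14.$$

This contradiction proves condition 3. $\square$

## 5. Rigidity of rotation-invariant vectors

In this section Hilbert spaces are real, and representations are orthogonal but are not assumed continuous. A vector is *continuous* for a group of translations if its orbit map is norm-continuous. The continuous vectors form a closed invariant subspace.

The following is the analogue, for the full motion group, of the rigidity theorem of [7].

**Theorem 8.** *Let the group of orientation-preserving isometries of $\mathbb C$ be represented on $H$. Write $S_z$ for the translations and $R_k$, $|k|=1$, for the rotations about $0$. Let $H_c$ be the space of vectors continuous for $(S_z)_{z\in\mathbb C}$. If $w\perp H_c$ is fixed by every $R_k$, then $\langle S_zw,w\rangle=0$ for all $z\ne0$.*

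We use a positive, translation-invariant linear functional $\int^*$ that extends the Riemann integral to all bounded functions on $\mathbb R$ of bounded support. One obtains it by periodising and applying an invariant mean on the abelian group $\mathbb R/\mathbb Z$. Integrals of Hilbert-space-valued functions are defined weakly.

**Lemma 9.** *Let $\pi$ be a representation of $\mathbb R$, and let $\xi$ be orthogonal to its continuous vectors. For every non-constant real polynomial $P$, compact interval $J$, continuous $q:J\to\mathbb R$ and vector $\eta$,*

$$\int_J^*q(t)\langle\pi(P(t))\xi,\eta\rangle\,dt=0.$$

*Proof.* Approximating $q$ by step functions, it suffices to show that $\xi_J=\int_J^*\pi(P(t))\xi\,dt$ is zero for every $J$. We use van der Corput's induction on the degree.

If $P(t)=at+b$, then $\|\pi(ah)\xi_J-\xi_J\|\le2|h|\|\xi\|$. So $\xi_J$ is continuous. It is also orthogonal to all continuous vectors, so it is zero.

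If $\deg P\ge2$, choose distinct $t_1,\dots,t_n\in[0,\delta]$. Then $\xi_J$ is within $2\delta\|\xi\|$ of

$$\int_J^*\frac1n\sum_{j=1}^n\pi(P(t+t_j))\xi\,dt.$$

By Cauchy–Schwarz, the squared norm of this vector is at most

$$\frac{|J|}{n^2}\sum_{j,l}\int_J^*\big\langle\pi\big(P(t+t_j)-P(t+t_l)\big)\xi,\xi\big\rangle\,dt=\frac{|J|^2\|\xi\|^2}{n}.$$

Here the terms with $j\ne l$ vanish by induction. Let $n\to\infty$ and $\delta\to0$. $\square$

*Proof of Theorem 8.* By rotation invariance we may write $\langle S_zw,w\rangle=F(|z|^2)$.

*Lines.* For a line $\ell$ through $0$, let $\Pi_\ell$ be the orthogonal projection onto the vectors continuous along $\ell$. It commutes with translations, so it preserves continuity along any other line $\ell'$. Thus $\Pi_\ell\Pi_{\ell'}w\in H_c$, and hence $\Pi_\ell w\perp\Pi_{\ell'}w$.

These infinitely many orthogonal vectors have equal norms by rotation invariance. Since $\langle w,\Pi_\ell w\rangle=\|\Pi_\ell w\|^2$, Bessel's inequality forces them to vanish. Lemma 9, applied to real translations, now gives

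$$\int_J^*t^2F(t^2)\,dt=0\quad\text{for every compact interval }J.\tag{7}$$

*Squared distances.* Fix $L>0$. Consider the bounded functions $V:\mathbb R\to H$ of bounded support, with the semi-inner product $\int^*\langle V(s),W(s)\rangle\,ds$. Taking the quotient by null vectors and completing gives a Hilbert space. The shifts $(\pi(t)V)(s)=V(s+t)$ form a representation of $\mathbb R$ on it.

Let $V(s)=S_{\sqrt s}w$ on $[0,L]$ and $W(s)=S_{i\sqrt{-s}}w$ on $[-L,0]$, both zero elsewhere. For $-t\le s\le0$ we have $|\sqrt{s+t}-i\sqrt{-s}|^2=t$. Therefore

$$\langle\pi(t)V,W\rangle=tF(t)\qquad(0\le t\le L).$$

Write $V=V_c+V'$, where $V_c$ is continuous for $\pi$ and $V'$ is orthogonal to the continuous vectors. By (7) and Lemma 9, the continuous function $\langle\pi(t^2)V_c,W\rangle$ has integral zero over every subinterval of $[0,\sqrt L]$. So it vanishes there, and $tF(t)=\langle\pi(t)V',W\rangle$ on $[0,L]$.

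Since $L$ is arbitrary, Lemma 9 with $q=1/P$ gives

$$\int_J^*F(P(t))\,dt=0\tag{8}$$

for every non-constant polynomial $P$ that is positive on $J$.

*Circles.* Fix $r>0$ and $n\ge2$. For every $\theta$ we have $F(r^2)=\big\langle\frac1n\sum_{j=1}^nS_{re^{ij\theta}}w,\,w\big\rangle$. So

$$F(r^2)^2\le\|w\|^2\Big(\frac{\|w\|^2}{n}+\frac1{n^2}\sum_{j\ne l}F\big(2r^2(1-\cos((j-l)\theta))\big)\Big).$$

By the Chebyshev identities, each argument of $F$ in the sum is a non-constant polynomial in $t=\cos\theta$. It is positive for $\pi/(2n)\le\theta\le\pi/n$. Average the inequality over the corresponding interval of $t$ and use (8). This gives $F(r^2)^2\le\|w\|^4/n$. Now let $n\to\infty$. $\square$

## 6. Proof of Theorem 1

Suppose that some colouring of $\mathbb C$ gives every copy of $T$ exactly two colours. We construct a Borel colouring that contradicts Theorem 6.

**An invariant random colouring.** Consider the equivalence relations on $\mathbb C$ under which each copy of $T$ meets exactly two classes. They form a non-empty compact subset of $\{0,1\}^{\mathbb C\times\mathbb C}$. The group of orientation-preserving isometries is solvable, and hence amenable as a discrete group. So it preserves a Radon probability measure on this set.

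Sample a relation and give its classes independent uniform labels in $[0,1]$. Formally, do this on finite sets and apply Kolmogorov's extension theorem. We obtain a process $(X_x)_{x\in\mathbb C}$ with invariant law, in which each fixed copy almost surely receives exactly two values. The group acts on the space $H=L^2$ of the process, with $S_zX_x=X_{x+z}$ and $R_kX_x=X_{kx}$.

**Conditional pairwise independence.** For $\varphi\in C[0,1]$, let $G_\varphi(x)$ be the orthogonal projection of $\varphi(X_x)$ onto $H_c$. The projection commutes with the group. So $G_\varphi(x)=S_xG_\varphi(0)$ is $L^2$-continuous in $x$, and $R_kG_\varphi(x)=G_\varphi(kx)$.

Truncation at $\pm\|\varphi\|_\infty$ preserves $H_c$ and does not increase the distance to $\varphi(X_x)$. Hence $G_\varphi(x)$ is bounded.

Let $\mathcal B$ be the $\sigma$-algebra generated by all the $G_\varphi(x)$. Polynomials in these bounded variables lie in $H_c$ and are dense in $L^2(\mathcal B)$. It follows that

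$$G_\varphi(x)=\mathbb E[\varphi(X_x)\mid\mathcal B].$$

Put $w_\varphi=\varphi(X_0)-G_\varphi(0)$. By Theorem 8, its translates are pairwise orthogonal. Let $b$ be one of the polynomials above, let $\psi\in C[0,1]$, and let $z\ne0$. For every rotation $k$,

$$\mathbb E[b\,w_\varphi\,S_zw_\psi]=\mathbb E[(R_kb)\,w_\varphi\,S_{kz}w_\psi].$$

Let $k\to1$ through distinct values. Then $(R_kb)w_\varphi\to bw_\varphi$ in $L^2$. The bounded orthogonal sequence $S_{kz}w_\psi$ tends weakly to zero. So the left side vanishes, which gives $\mathbb E[w_\varphi\,S_zw_\psi\mid\mathcal B]=0$.

By translation invariance, $X_x$ and $X_y$ are conditionally independent given $\mathcal B$ whenever $x\neq y$.

**Laws as colours.** Let $g(x)\in\mathcal P$ be the conditional law of $X_x$ given $\mathcal B$. The process $g$ is continuous in probability, so we may take a jointly measurable version.

Any fixed copy $xyz$ lies in a countable set $D$ as in Proposition 7. Almost surely, the regular conditional law of $(X_v)_{v\in D}$ given $\mathcal B$ satisfies the hypotheses of that proposition. So $(g(x),g(y),g(z))$ is almost surely admissible.

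By Fubini's theorem we can fix an outcome for which the Borel colouring $g:\mathbb C\to\mathcal P$ is admissible on a.e. copy. By condition 3, a.e. copy is not monochromatic under $g$. It remains to exclude rainbow copies.

For $t\ne u$, call $s$ a *centre for $\{t,u\}$* if $(s,t,u)$ is admissible and $\|s\|\notin\{\|t\|,\|u\|\}$. In an admissible triple of distinct measures, one is a centre for the other two. Indeed, by condition 3 the function $\|\cdot\|^2$ is strictly convex on their line, so it takes each value at most twice.

The following statements hold for a.e. hexagon of either family, with centre $x$. If $g(x)$ is a centre for $\{t,u\}$ and some vertex has colour $t$, then by (5) the vertex colours alternate $t,u,t,u,t,u$. In that case Lemma 2 shows that both colour classes have positive measure.

So, up to a null set, every rainbow copy arises from one of countably many pairs $\{t,u\}$. For each such pair, apply Lemma 5 with

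$$A=g^{-1}(t),\qquad S=\{x:g(x)\text{ is a centre for }\{t,u\}\}.$$

It shows that a.e. hexagon centred in $S$ misses $A$. Hence the rainbow copies form a null set.

Thus a.e. copy of $T$ has exactly two colours under $g$. This contradicts Theorem 6 and proves Theorem 1. $\blacksquare$
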